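\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
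\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dd}{\,\mathrm{d}}

\title{On the pointwise local $L^2$-Bound of the Eisenstein Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jana and Kamber conjectured that the local $L^2$-norm of a unitary Eisenstein series is poly-logarithmic in its parameters, and proved bounds of this strength on average. We bound the norm at each individual point of the spectrum. For $\GL_n$, with arbitrary square-integrable data, level and $K_\infty$-type, we prove the conjectured bound up to explicit terms coming from at most one exceptional zero of each Rankin--Selberg $L$-function involved. We show that the conjecture itself is \emph{equivalent} to the standard zero-free region for $L(s,\sigma\times\tilde\sigma')$ with $\sigma\not\cong\sigma'$.

The main tool is an inequality, valid for every reductive group, which bounds a truncated Eisenstein series by rank-one data and first derivatives only. Applications include an unconditional bound of Lindel\"of strength in the continuous parameter for every $n$, and in all parameters for $n\le5$.
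\end{abstract}

\maketitle

\section{Introduction}

The continuous spectrum of an arithmetic quotient is built from the unitary Eisenstein series. These are normalized by their inducing data, and the normalization does not tell us how much mass they place on a fixed compact set. That mass enters whenever a spectral expansion is used to count lattice points. In this paper we estimate it for an individual Eisenstein series.

\subsection{Local \texorpdfstring{$L^2$}{L2}-bound}

Let $G$ be a connected reductive group over a number field $F$, and put $[G]:=G(F)\backslash G(\bbA)^1$. Let $P$ be a parabolic subgroup with Levi subgroup $M$, let $\varphi\in\calA^2(P)$ be a square-integrable inducing vector of norm one, and let $\lambda\in i(\fa_M^G)^*$. Jana and Kamber \cite[(1.3)]{JK} expect that for every compact $\Omega\subset[G]$,
\begin{equation}\label{eq:conj}
\int_\Omega|\Eis(\varphi,\lambda)(x)|^2\dd x\ll_\Omega(\log\calC)^{\dim\fa_M^G},
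\end{equation}
where $\calC$ bounds $\|\lambda\|$ and the complexity of $\varphi$.

They prove poly-logarithmic bounds after averaging $\lambda$ over a unit ball, for groups with the properties (TWN+) and (BD) of Finis--Lapid--M\"uller. Miller \cite{Mil} had treated such averages on $\GL_3$. The pointwise problem is left open in \cite{JK}. Outside small rank, the only case recorded there is Zhang's \cite{Zha}, for the degenerate series of type $(n-1,1)$. For general data on $\GL_n$, pointwise bounds of polynomial strength are due to Lapid \cite{Lap}, Chaudouard \cite{Cha} and Boisseau \cite{Boi}.

Assing and Blomer \cite[Hypothesis 1]{AB} formulated a weaker pointwise bound, which loses $q^\epsilon$ in the level $q$ and a power of the spectral parameter. They outline how it follows from Siegel-type lower bounds for Rankin--Selberg $L$-functions, and note that these bounds are available for $n\le4$. They refer elsewhere for the cancellations needed for residual data, a case which \cite{JK} lists among the unresolved difficulties.

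\subsection{Main results}\label{sec:main}

We begin with $G=\GL_n$ and $M=\GL_{n_1}\times\dots\times\GL_{n_k}$. Cuspidal representations are normalized to be trivial on the positive real scalars. By \cite{MW89}, a discrete automorphic representation of $M$ has the form
\[
\pi=\bigotimes_{i=1}^k\mathrm{Speh}(\sigma_i,d_i),\qquad \sigma_i\text{ cuspidal on }\GL_{m_i},\quad n_i=m_id_i.
\]
We write $\lambda=(\lambda_1,\dots,\lambda_k)$ for the character $\prod|\det|^{\lambda_i}$. Let $\varphi\in\calA^2_\pi(P)$ be a unit vector of $K_\infty$-type $\tau$, fixed by the principal congruence subgroup $K(\fq)$. Let $\calC\ge3$ be any number with
\begin{equation}\label{eq:C}
\Nm\fq,\quad\|\tau\|,\quad C(\sigma_i),\quad|\lambda_i|\ \le\ \calC\qquad(1\le i\le k).
\end{equation}
Here $\|\tau\|$ is the norm of a highest weight and $C(\sigma_i)$ is the analytic conductor. The least such $\calC$ is polynomially equivalent to the complexity used in \cite{JK}. For $\GL_n$ we understand \eqref{eq:conj} in this sense.

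Fix a sufficiently small $c>0$, in terms of $n$ and $F$. We call a zero $\rho$ of $L(s,\sigma_i\times\tilde\sigma_j)$ \emph{exceptional} if
\[
\Re\rho>1-c/\log\calC\quad\text{and}\quad|\Im\rho|\le3\calC.
\]
There is at most one such zero $\rho_{ij}$; see Lemma~\ref{lem:page}. We put
\[
X_{ij}(\lambda):=\frac{1-\Re\rho_{ij}}{|1+\lambda_i-\lambda_j-\rho_{ij}|^2}
\]
if $d_i=d_j$ and $\rho_{ij}$ exists, and $X_{ij}:=0$ otherwise.

Let $\Lambda^T$ be Arthur's truncation operator, with $T$ sufficiently dominant. For $T$ large in terms of $\Omega$, the left-hand side of \eqref{eq:conj} is at most $\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2$.

\begin{theorem}\label{thm:gln}
With the notation above,
\begin{equation}\label{eq:tree}
\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll\sum_{\Gamma}\prod_{\{i,j\}\in\Gamma}\big(\|T\|+\log\calC+X_{ij}(\lambda)\big),
\end{equation}
where $\Gamma$ runs over the trees on $\{1,\dots,k\}$. Moreover, if $X_{ij}=0$ for all pairs with $\sigma_i\not\cong\sigma_j$, then
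\begin{equation}\label{eq:sharp}
\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll(\|T\|+\log\calC)^{k-1}.
\end{equation}
\end{theorem}

The theorem is unconditional, and $k-1=\dim\fa_M^G$ is the conjectured exponent. Note that \eqref{eq:sharp} allows $L(s,\sigma_i\times\tilde\sigma_i)$ to have a Landau--Siegel zero. We do not exclude the other exceptional zeros. The next theorem says that doing so is exactly what remains of the conjecture.

\begin{theorem}\label{thm:equiv}
For each $n\ge2$ and each $F$, the following are equivalent.
\begin{enumerate}
\item The bound \eqref{eq:conj} holds for all unitary Eisenstein series on $\GL_2,\dots,\GL_n$.
\item There is a $c'>0$ such that, for all non-isomorphic cuspidal $\sigma$ on $\GL_m$ and $\sigma'$ on $\GL_{m'}$ with $m+m'\le n$,
\[
L(s,\sigma\times\tilde\sigma')\neq0\quad\text{for}\quad\Re s>1-\frac{c'}{\log\big(C(\sigma)C(\sigma')(3+|\Im s|)\big)}.
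\]
\end{enumerate}
In particular, the Generalized Riemann Hypothesis implies \eqref{eq:conj} for every $\GL_n$.
\end{theorem}

Now let $G$ be arbitrary and let $\pi$ be a discrete automorphic representation of $M$. Fix a $K_\infty$-type $\tau$ and an open-compact subgroup $K$. Each reduced root $\alpha\in\Sigma_M$ gives a rank-one Eisenstein series and a rank-one intertwining operator $M_\alpha(s)$ on the $(\tau,K)$-vectors. Both are functions of $s=\lambda_\alpha:=\langle\lambda,\alpha^\vee\rangle$. Let $Z_\alpha$ be the multiset of their poles in $\Re s>0$, and put
\begin{equation}\label{eq:W}
W_\alpha(s):=\|M_\alpha'(s)\|+\sum_{z\in Z_\alpha}\frac{\Re z}{|s-z|^2},\qquad s\in i\R.
\end{equation}
Precise definitions are in Section~\ref{sec:eis}.

\begin{theorem}\label{thm:general}
For every $G$, every unit $\varphi\in\calA_\pi^2(P)^{\tau,K}$ and every $\lambda\in i(\fa_M^G)^*$,
\[
\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll\sum_B\prod_{\alpha\in B}\big(\|T\|+W_\alpha(\lambda_\alpha)\big),
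\]
where $B\subset\Sigma_M$ runs over the bases of $(\fa_M^G)^*$. The implied constant depends only on $G$.
\end{theorem}

\begin{remark}
Here $\pi$ may be residual and $\lambda$ may be singular. The proof uses neither a classification of the residual spectrum nor the properties (TWN+) and (BD). Estimating $W_\alpha$ is a separate problem in rank one, which we do not solve for general $G$ and $\pi$.
\end{remark}

\subsection{Applications}\label{sec:applications}

The following consequences are unconditional. The first three concern $\GL_n$.

\begin{cor}\label{cor:sharp}
The bound \eqref{eq:sharp} holds in each of the following cases.
\begin{enumerate}
\item For every $\pi$, at all points of the box $|\lambda_i|\le\calC$ outside at most $\binom k2$ slabs of the form $|\lambda_i-\lambda_j-i\gamma|<1/\log\calC$.
\item For every $\lambda$, if $\sigma_i\cong\sigma_j$ whenever $d_i=d_j$.
\item For every $\lambda$, if all $\sigma_i$ are self-dual. Here the constant may depend on $\pi$.
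\end{enumerate}
\end{cor}

\begin{cor}\label{cor:short}
If \eqref{eq:C} holds on the ball $\|\lambda-\lambda_0\|\le h$, then
\[
\int_{\|\lambda-\lambda_0\|\le h}\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\dd\lambda\ll\big(1+h(\|T\|+\log\calC)\big)^{k-1}.
\]
Thus \eqref{eq:conj} holds on average over every ball of radius $1/\log\calC$.
\end{cor}

The next corollary uses a recent zero-free region of Thorner \cite{Tho}. For fixed $\pi$, the earlier region of Harcos and Thorner \cite{HT} suffices.

\begin{cor}\label{cor:eps}
We have $\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll_{T,\epsilon}\calC^\epsilon$, with an ineffective constant, in each of the following cases.
\begin{enumerate}
\item All but at most one of the $\sigma_i$ are Hecke characters or lie in a fixed finite set.
\item $n\le5$. In particular, the hypothesis of Assing and Blomer holds for $n\le5$.
\end{enumerate}
\end{cor}

Finally, we give an application which includes the exceptional groups.

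\begin{cor}\label{cor:degenerate}
Let $G$ be split semisimple, let $P$ be any parabolic subgroup, and let $\varphi$ be the spherical vector induced from the trivial representation. Then \eqref{eq:conj} holds with $\calC=3+\|\lambda\|$.
\end{cor}

\begin{remark}
Let $F=\Q$ and $n\le3$. By \cite{HR}, condition (2) of Theorem~\ref{thm:equiv} then reduces to the absence of Landau--Siegel zeros of Dirichlet $L$-functions. This has been announced in \cite{OAI}, and so gives \eqref{eq:conj} in full for $\GL_3$ over $\Q$. Nothing else in this paper depends on \cite{OAI}.
\end{remark}

\subsection{High level sketch of the proof}

There are two obstacles to a proof by the Maass--Selberg relations. For residual data the relations are only asymptotic in $T$. At singular $\lambda$ they produce higher derivatives of intertwining operators. We argue by duality instead.

For a test function $f$ put $g(\lambda)=\langle\Lambda^T\Eis(\varphi,\lambda),f\rangle$. The spectral decomposition bounds the $L^2$-norm of $g$ by that of $f$. For each chamber of $(\fa_M^G)^*$, a functional equation turns $g$ into an element of the Hardy space of that chamber. Functions with all these properties form a reproducing kernel Hilbert space, whose kernel comes from a $(G,M)$-family. On the diagonal, a formula of Finis and Lapid \cite{FL} expresses the kernel through first derivatives. The Cauchy--Schwarz inequality then gives Theorem~\ref{thm:general}. Membership in a Hardy space is a qualitative property, so no uniform information on residues is needed.

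In rank one this space is essentially the model space of Lax and Phillips \cite{LP}. Our formula for the projection onto it imitates the signed decomposition of a polytope into cones, due to Varchenko and Lawrence \cite{Law}. The link between truncated Eisenstein series and zero-free regions goes back to Sarnak \cite{Sar} and Gelbart--Lapid \cite{GL}, who work with Whittaker coefficients. For Theorem~\ref{thm:equiv} we use Hecke translates to carry the mass created by an exceptional zero into a fixed compact set.

\subsection{Conventions}

Implied constants depend only on $G$, $F$ and $c$, unless indicated otherwise. Norms of operators are operator norms. Zeros and poles are counted with multiplicity.

\section{Global Preliminaries}

\subsection{Eisenstein series}\label{sec:eis}

Our general references are \cite{Art05,MW95}. Put $\fa:=\fa_M^G$ and $r:=\dim\fa$. Let $\calP(M)$ be the set of parabolic subgroups with Levi subgroup $M$. For $Q\in\calP(M)$, let $\Sigma_Q\supset\Delta_Q$ be its reduced roots and its simple roots, and let $\Sigma_M:=\bigcup_Q\Sigma_Q$. We write $Q|^\alpha Q'$ if $\Sigma_Q\setminus\Sigma_{Q'}=\{\alpha\}$.

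The spaces $V_Q:=\calA^2_\pi(Q)^{\tau,K}$ are finite-dimensional. The intertwining operators $M_{Q'|Q}(\lambda)\colon V_Q\to V_{Q'}$ satisfy $M_{Q''|Q'}M_{Q'|Q}=M_{Q''|Q}$, and
\begin{equation}\label{eq:FE}
\Eis_Q(\varphi,\lambda)=\Eis_{Q'}(M_{Q'|Q}(\lambda)\varphi,\lambda).
\end{equation}
On $i\fa^*$ the Eisenstein series are holomorphic, and the operators are holomorphic and unitary. For $Q_1\supset Q$ we write $\Eis_Q^{Q_1}$ for the series summed over $Q(F)\backslash Q_1(F)$.

Let $Q|^\alpha Q'$, and let $Q_\alpha$ be the group generated by $Q$ and $Q'$. Then $M_{Q'|Q}(\lambda)$ depends only on $s=\lambda_\alpha$. So does $\Eis_Q^{Q_\alpha}(\varphi,\lambda)$, up to the factor $e^{\langle\lambda,H_{Q_\alpha}(\cdot)\rangle}$. For $\Re z>0$, the multiplicity of $z$ in $Z_\alpha$ is the largest order of a pole at $s=z$ of either function, over all $Q|^\alpha Q'$ and $\varphi\in V_Q$. In \eqref{eq:W}, $\|M'_\alpha(s)\|$ means the maximum of $\|M'_{Q'|Q}(s)\|$ over these pairs.

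\subsection{Truncation}\label{sec:trunc}

We use the following facts from \cite[\S1]{Art80}. The operator $\Lambda^T$ is an orthogonal projection of $L^2([G])$. It sends smooth functions of uniform moderate growth to rapidly decreasing functions. If $Q_1$ is a standard maximal parabolic subgroup with fundamental weight $\varpi$, then the constant term of $\Lambda^Tf$ along $Q_1$ vanishes at $x$ unless $\langle\varpi,H_{Q_1}(x)-T\rangle\le0$. By conjugation, for every maximal $Q_1\supset M$ this constant term is supported where
\begin{equation}\label{eq:support}
\langle\varpi,H_{Q_1}(x)\rangle\le c_1\|T\|,
\end{equation}
with $c_1$ depending only on $G$.

\subsection{Growth and singularities}

The matrix coefficients of the rank-one intertwining operators are meromorphic functions of finite order. This is due to M\"uller \cite{Mul00,Mul02}. We need the corresponding qualitative statement for Eisenstein series.

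\begin{lemma}\label{lem:order}
Let $\varphi\in V_Q$. There are non-zero entire functions $D_\alpha$ of finite order such that $\prod_{\alpha\in\Sigma_Q}D_\alpha(\lambda_\alpha)\,\Lambda^T\Eis_Q(\varphi,\lambda)$ is an entire $L^2$-valued function of finite order.
\end{lemma}

\begin{proof}
First let $\varphi$ be cuspidal. Choose $D_\alpha$ to clear the denominators of the rank-one operators, and let $D$ be the product. The cuspidal constant terms of $D\,\Eis_Q$ are entire, hence so is $D\,\Eis_Q$. Put $\Phi:=D\,\Lambda^T\Eis_Q$. By Langlands' inner product formula \cite[Proposition 15.3]{Art05}, a non-zero polynomial times $\langle\Phi(\lambda),\Phi(\bar\lambda')\rangle$ has finite order. An entire quotient of such a function by a polynomial again has finite order. Taking $\lambda'=\bar\lambda$ proves the claim.

In general, Langlands' construction of the residual spectrum \cite[Chapters V--VI]{MW95} writes $\varphi$ as a finite sum of Laurent coefficients at $z=0$ of series $\Eis_{P_1}^Q(\phi,\nu+z\nu')$. Here $\phi$ is cuspidal and $\nu'$ is generic. Then $\Eis_Q(\varphi,\lambda)$ is the same sum of Laurent coefficients of $\Eis_{P_1}(\phi,\nu+z\nu'+\lambda)$. This is clear for sufficiently dominant $\lambda$, and follows in general by continuation.

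Factor the denominator from the cuspidal case as $D_1(z)D_2(z,\lambda)$, where $D_1$ collects the roots of $M$. Each Laurent coefficient becomes entire of finite order after multiplication by a power of $D_2(0,\lambda)$. The function $D_2(0,\lambda)$ is a product of the required shape.
\end{proof}

\begin{lemma}\label{lem:poles}
Let $\alpha\in\Sigma_Q$ and $\Re z>0$. The order of the pole of $\Lambda^T\Eis_Q(\varphi,\lambda)$ along $\lambda_\alpha=z$ is at most the multiplicity of $z$ in $Z_\alpha$. If the rank-one Eisenstein series attached to $\alpha$ all vanish at $s=0$, then $\Eis_Q(\varphi,\lambda)$ vanishes along $\lambda_\alpha=0$.
\end{lemma}

\begin{proof}
Choose $Q_1\in\calP(M)$ with $\alpha\in\Delta_{Q_1}$. Then $M_{Q_1|Q}$ is a product of rank-one operators for roots other than $\pm\alpha$, so it is regular at a generic point of the hyperplane. By \eqref{eq:FE} we may therefore assume $\alpha\in\Delta_Q$. Now
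\[
\Eis_Q(\varphi,\lambda)(x)=\sum_{\gamma\in Q_\alpha(F)\backslash G(F)}\Eis_Q^{Q_\alpha}(\varphi,\lambda)(\gamma x).
\]
After clearing the pole of the summand, this converges locally uniformly when $\lambda_\alpha$ is bounded and the other simple coordinates have large real part. That region contains an open subset of the hyperplane, and both claims follow.
\end{proof}

\section{A Reproducing Kernel}

\subsection{Hardy spaces}

We write $H^p$ for the Hardy space of the half-plane $\Re s>0$. The following is a form of the Phragm\'en--Lindel\"of principle.

\begin{lemma}\label{lem:PL}
Let $g$ be meromorphic on $\CC$ of finite order, and let $\vartheta$ be holomorphic and bounded by $1$ on $\Re s\ge0$. Assume that $h:=\vartheta g$ is holomorphic on $\Re s\ge0$ and bounded on some half-plane $\Re s\ge s_1$. If $h\in L^p(i\R)$ with $p\in\{2,\infty\}$, then $h\in H^p$.
\end{lemma}

\begin{proof}
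By the minimum modulus theorem there are $N$ and radii $y_j\to\infty$ with $\log|g|\le y_j^N$ on $|s|=y_j$. Majorize $\log^+|h|$ by its boundary values on the domain $\{0<\Re s<s_1,\ |s|<y_j\}$. Seen from a fixed point, the two arcs have exponentially small harmonic measure. On $i\R$ the harmonic measure is at most the Poisson kernel $\mathrm P$ of the half-plane. Letting $j\to\infty$ gives
\[
\log^+|h|\le\mathrm P[\log^+|h|]+O_h(1)
\]
on the strip, and hence on the half-plane. By Jensen's inequality, $|h|\ll_h1+\mathrm P[|h|]$. This settles $p=\infty$. For $p=2$ it shows that $h(s)/(1+\epsilon s)\in H^2$ for every $\epsilon>0$. These functions have norm at most $\|h\|_{L^2(i\R)}$, and we let $\epsilon\to0$.
\end{proof}

For $u\in L^2(i\fa^*)$ we write $u(\lambda)=\int_\fa\hat u(H)e^{-\langle\lambda,H\rangle}\dd H$, with $\dd\lambda$ dual to $\dd H$. For a cone $C\subset\fa$, let $\Pi_C$ be the orthogonal projection which restricts $\hat u$ to $C$. Let $C_Q$ be the cone spanned by the coroots of $\Delta_Q$, and let $\calH_Q$ be the image of $\Pi_{C_Q}$. We use the same notation for vector-valued functions. Arthur's polynomial $\theta_Q$ is the multiple of $\prod_{\alpha\in\Delta_Q}\lambda_\alpha$ defined by
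\[
\theta_Q(\lambda)^{-1}=\int_{C_Q}e^{-\langle\lambda,H\rangle}\dd H
\]
for $\Re\lambda$ in the chamber of $Q$.

The Paley--Wiener theorem in one variable has two consequences. First, if $\alpha\in\Sigma_Q$, multiplication by an $H^\infty$ function of $\lambda_\alpha$ preserves $\calH_Q$. Second, let $\varpi$ run over the basis dual to the coroots of $\Delta_Q$. Then $u\in\calH_Q$ provided that, for each $\varpi$ and almost every $\lambda$, the function $s\mapsto u(\lambda+s\varpi)$ lies in $H^2$.

\subsection{Inner families}

\begin{defn}
An \emph{inner family} consists of unitary maps $S_{Q'|Q}(\lambda)\colon V_Q\to V_{Q'}$, for $Q,Q'\in\calP(M)$, which are real-analytic in $\lambda\in i\fa^*$ and satisfy the following.
\begin{enumerate}
\item $S_{Q''|Q'}S_{Q'|Q}=S_{Q''|Q}$.
\item If $Q|^\alpha Q'$, then $S_{Q'|Q}$ is a function of $s=\lambda_\alpha$, holomorphic and of norm at most $1$ on $\Re s\ge0$.
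\end{enumerate}
We put $w_\alpha(\lambda):=\max_{Q|^\alpha Q'}\|S'_{Q'|Q}(\lambda_\alpha)\|$ and
\[
\calK(S):=\{u\in L^2(i\fa^*,V_P^*)\mid uS_{P|Q}\in\calH_Q\text{ for all }Q\in\calP(M)\}.
\]
\end{defn}

\begin{prop}\label{prop:kernel}
Let $u\in\calK(S)$ be smooth and let $\mu\in i\fa^*$.
\begin{enumerate}
\item We have $\|u(\mu)\|^2\ll\|u\|_2^2\sum_B\prod_{\alpha\in B}w_\alpha(\mu)$, with $B$ as in Theorem~\ref{thm:general}.
\item Assume that all $w_\alpha$ are at most $\ell$ on the ball of radius $1/\ell$ around $\mu$. Then $\|\nabla^ju(\mu)\|^2\ll_j\ell^{r+2j}\|u\|_2^2$ for every $j\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider
\[
\mathbf K(\lambda,\mu):=\sum_{Q\in\calP(M)}\frac{S_{P|Q}(\lambda)S_{Q|P}(\mu)}{\theta_Q(\mu-\lambda)}.
\]
If $Q|^\alpha Q'$, the numerators for $Q$ and $Q'$ agree when $\lambda_\alpha=\mu_\alpha$. So the poles cancel in pairs, as for any $(G,M)$-family \cite[\S17]{Art05}, and $\mathbf K$ is holomorphic near $i\fa^*\times i\fa^*$. We claim that it is the kernel of the orthogonal projection onto $\calK(S)$.

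Fix $Q_0\in\calP(M)$. For each $Q$, let $C_Q^{Q_0}$ be the cone spanned by those of the vectors $\pm\alpha^\vee$, $\alpha\in\Delta_Q$, which are positive for $Q_0$. Let $\epsilon_Q$ be the product of the signs chosen. The operator
\[
\Pi u:=\sum_Q\epsilon_Q\,\Pi_{C_Q^{Q_0}}(uS_{P|Q})\,S_{Q|P}
\]
is bounded and self-adjoint, since each term is unitarily conjugate to plus or minus an orthogonal projection.

Let $\omega$ lie in the chamber of $Q_0$. For $v\in C_c^\infty$ we have
\[
\epsilon_Q\,\Pi_{C_Q^{Q_0}}v(\mu)=\lim_{t\to0^+}\int_{i\fa^*}\frac{v(\lambda)}{\theta_Q(\mu+t\omega-\lambda)}\dd\lambda.
\]
Since $S_{Q|P}(\mu+t\omega)\to S_{Q|P}(\mu)$, it follows for $u\in C_c^\infty$ that
\[
\Pi u(\mu)=\lim_{t\to0^+}\int u(\lambda)\mathbf K(\lambda,\mu+t\omega)\dd\lambda=\int u(\lambda)\mathbf K(\lambda,\mu)\dd\lambda.
\]
In particular, $\Pi$ does not depend on $Q_0$.

Each $C_Q^{Q_0}$ is contained in $C_{Q_0}$. Along a minimal gallery, $S_{Q|Q_0}$ factors into $H^\infty$ functions of $\lambda_\alpha$ with $\alpha\in\Sigma_{Q_0}$. Hence $(\Pi u)S_{P|Q_0}\in\calH_{Q_0}$ for every $u$. As $Q_0$ is arbitrary, the image of $\Pi$ lies in $\calK(S)$. Conversely, let $u\in\calK(S)$. For $Q\ne Q_0$ the set $C_Q\cap C_Q^{Q_0}$ has measure zero. So only the term $Q=Q_0$ survives, and $\Pi u=u$. This proves the claim.

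For $u\in\calK(S)$ and a test function $\phi$ we now have $|\langle u,\phi\rangle|^2\le\|u\|_2^2\langle\Pi\phi,\phi\rangle$. Let $\phi$ tend to a unit vector times a derivative of the Dirac mass at $\mu$. For every partial derivative $\partial$, of any order, we obtain
\begin{equation}\label{eq:CS}
\|\partial u(\mu)\|^2\le\|u\|_2^2\,\|(\partial\otimes\partial)\mathbf K(\mu,\mu)\|.
\end{equation}

For (1) we use the following theorem of Finis and Lapid \cite[Theorem 8.1]{FL}; see also \cite[Theorem 4]{FLM11}. Let $c_Q(\nu)$ be power series with values in $\mathrm{End}(V_P)$ and $c_Q(0)=1$. Assume that $c_{Q'}c_Q^{-1}$ depends only on $\nu_\alpha$ whenever $Q|^\alpha Q'$. Then the value of $\sum_Qc_Q/\theta_Q$ at $0$ is a linear combination of products of $r$ derivatives $(c_{Q'}c_Q^{-1})'(0)$ whose roots form a basis. The coefficients depend only on the root system.

We apply this to $c_Q(\nu)=S_{P|Q}(\mu)S_{Q|P}(\mu+\nu)$. The value at $0$ is $\mathbf K(\mu,\mu)$, and
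\[
c_{Q'}(\nu)c_Q(\nu)^{-1}=S_{P|Q'}(\mu)\,S_{Q'|Q}(\mu_\alpha+\nu_\alpha)\,S_{Q|P}(\mu).
\]
The derivative at $0$ has norm at most $w_\alpha(\mu)$. With \eqref{eq:CS}, this gives (1).

For (2), let $S=S_{Q'|Q}$ with $Q|^\alpha Q'$, and suppose $\|S'(it)\|\le\ell$. For a unit vector $v$ put $\psi(s):=\langle S(s)v,S(it)v\rangle$. Unless $\psi\equiv1$, the function $(1+\psi)/(1-\psi)$ has positive real part on $\Re s>0$, and a pole at $it$ with residue at least $2/\ell$. By the Herglotz representation, its real part at $x+it$ is at least $2/(\ell x)$. Thus $|\psi(x+it)|\ge1/3$ for $0\le x\le1/\ell$, and so $\|S(x+it)^{-1}\|\le3$.

The reflection $S(s)=(S(-\bar s)^*)^{-1}$ now bounds $S^{\pm1}(x+it)$ by $3$ for $|x|\le1/\ell$. Hence all numerators of $\mathbf K$ are holomorphic and $O(1)$ on a complex ball of radius $\asymp1/\ell$ around $(\mu,\mu)$. On this ball $\mathbf K$ is holomorphic, and
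\[
\|\mathbf K(\lambda,\lambda')\|\prod_{\alpha\in\Sigma_P}\ell\,|\lambda'_\alpha-\lambda_\alpha|\ll\ell^r.
\]
The maximum principle removes the linear factors one at a time, on slightly smaller balls. So $\|\mathbf K\|\ll\ell^r$, and (2) follows from Cauchy's estimates and \eqref{eq:CS}.
\end{proof}

\section{A Bound for General Reductive Groups}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}. We may assume that the sums in \eqref{eq:W} converge, as otherwise there is nothing to prove. Let $b_\alpha$ be the Blaschke product of the right half-plane with zeros $Z_\alpha$. It is meromorphic on $\CC$, and for $s\in i\R$,
\[
|b_\alpha(s)|=1,\qquad|b_\alpha'(s)|=2\sum_{z\in Z_\alpha}\frac{\Re z}{|s-z|^2}.
\]
Let $a$ be a sufficiently large constant multiple of $\|T\|$. We put
\begin{equation}\label{eq:S}
\begin{gathered}
\vartheta_\alpha(s):=e^{-as}b_\alpha(s),\qquad\Theta_Q(\lambda):=\prod_{\alpha\in\Sigma_Q}\vartheta_\alpha(\lambda_\alpha),\\
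S_{Q'|Q}:=\frac{\Theta_Q}{\Theta_{Q'}}M_{Q'|Q}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:inner}
The family $S$ is inner, and $w_\alpha(\lambda)\ll\|T\|+W_\alpha(\lambda_\alpha)+W_{-\alpha}(-\lambda_\alpha)$.
\end{lemma}

\begin{proof}
If $Q|^\alpha Q'$, then
\[
S_{Q'|Q}(s)=\vartheta_{-\alpha}(-s)^{-1}\cdot\vartheta_\alpha(s)M_{Q'|Q}(s).
\]
The first factor equals $\overline{\vartheta_{-\alpha}(\bar s)}$, so it is holomorphic and bounded by $1$ on $\Re s\ge0$. The second is holomorphic there by the definition of $Z_\alpha$.

For large $\Re s$ the operator $M_{Q'|Q}(s)$ is an absolutely convergent integral over a unipotent group opposite to $Q$. Its dependence on $s$ is through $e^{s\langle\varpi,H_Q(\cdot)\rangle}$, where $\varpi$ is the fundamental weight dual to $\alpha^\vee$. On that group $\langle\varpi,H_Q(\cdot)\rangle$ is bounded above in terms of $G$. So $e^{-as}M_{Q'|Q}(s)$ is bounded on a right half-plane. By Lemma~\ref{lem:PL}, $\vartheta_\alpha M_{Q'|Q}$ lies in $H^\infty$. It is unitary on $i\R$, so its norm is at most $1$. The product rule gives the bound on $w_\alpha$.
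\end{proof}

Fix $f\in C_c^\infty([G])$. We define $g_Q(\lambda)\in V_Q^*$ by
\[
g_Q(\lambda)\varphi:=\langle\Lambda^T\Eis_Q(\varphi,\lambda),f\rangle=\langle\Eis_Q(\varphi,\lambda),\Lambda^Tf\rangle.
\]

\begin{prop}\label{prop:member}
The function $u:=\Theta_Pg_P$ lies in $\calK(S)$, and $\|u\|_2\ll\|f\|_2$.
\end{prop}

\begin{proof}
Since $\Lambda^Tf$ is rapidly decreasing, the $g_P(\lambda)\varphi$ are, up to conjugation, among its coefficients in Langlands' spectral decomposition. Bessel's inequality gives $\|g_P\|_2\ll\|\Lambda^Tf\|_2\le\|f\|_2$.

By \eqref{eq:FE}, $uS_{P|Q}=\Theta_Qg_Q$. Fix $\varphi\in V_Q$ and a fundamental weight $\varpi$ of $Q$. It suffices to show that for almost every $\lambda\in i\fa^*$ the function
\[
h(s):=\Theta_Q(\lambda+s\varpi)\,g_Q(\lambda+s\varpi)\varphi
\]
satisfies the hypotheses of Lemma~\ref{lem:PL} with $p=2$. For almost every $\lambda$, the second factor has finite order by Lemma~\ref{lem:order}, and $h\in L^2(i\R)$ by Fubini's theorem.

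By Lemma~\ref{lem:order}, the poles of $g_Q$ lie on hyperplanes $\lambda_\alpha=z$ with $\alpha\in\Sigma_Q$. None meets $i\fa^*$, so $\Re z\ne0$. Such a hyperplane can therefore contain $\lambda+s\varpi$ with $\Re s\ge0$ only if $\Re z>0$. In that case $\Theta_Q$ cancels the pole, by Lemma~\ref{lem:poles}. Thus $h$ is holomorphic on $\Re s\ge0$.

Finally, let $Q_1\supset Q$ be the maximal parabolic subgroup attached to $\varpi$. For $\Re s\ge s_1$ with $s_1$ large, we unfold the absolutely convergent sum over $Q_1(F)\backslash G(F)$ and get
\[
g_Q(\lambda+s\varpi)\varphi=\int\Eis_Q^{Q_1}(\varphi,\lambda)(x)\,e^{s\langle\varpi,H_{Q_1}(x)\rangle}\,\overline{(\Lambda^Tf)_{Q_1}(x)}\dd x.
\]
The integral is over $N_{Q_1}(\bbA)Q_1(F)\backslash G(\bbA)^1$ and converges absolutely. By \eqref{eq:support} it is $O(e^{c_1\|T\|\Re s})$, with a constant independent of $s$. Since $|\Theta_Q(\lambda+s\varpi)|\le e^{-a\Re s}$, the function $h$ is bounded on $\Re s\ge s_1$.
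\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:member}, Proposition~\ref{prop:kernel}(1) and Lemma~\ref{lem:inner},
\[
|\langle\Lambda^T\Eis(\varphi,\lambda),f\rangle|^2\le\|u(\lambda)\|^2\ll\|f\|_2^2\sum_B\prod_{\alpha\in B}\big(\|T\|+W_\alpha(\lambda_\alpha)\big).
\]
Here we used that the set of bases is stable under changes of sign. We conclude by taking the supremum over $f$ of norm one.
\end{proof}

\section{Bounds in Rank One for \texorpdfstring{$\GL_n$}{GL(n)}}

We return to the notation of Section~\ref{sec:main} and put $\calL:=\log\calC$. Fix the root $\alpha$ with $\lambda_\alpha=\lambda_i-\lambda_j$. We abbreviate $(\sigma_i,m_i,d_i)$ to $(\sigma,m,d)$ and $(\sigma_j,m_j,d_j)$ to $(\sigma',m',d')$. The goal of this section is to estimate $W_\alpha$.

\subsection{Zeros of Rankin--Selberg \texorpdfstring{$L$}{L}-functions}

Let $\xi(s)=q^{s/2}L_\infty(s)L(s,\sigma\times\tilde\sigma')$ be the completed $L$-function. Let $e=1$ if $\sigma\cong\sigma'$, and $e=0$ otherwise. We use the standard facts collected in \cite[Chapter 5]{IK} and \cite[\S4]{Tho}. The function $(s(s-1))^e\xi(s)$ is entire of order one, and $\xi(s)$ is a unimodular multiple of $\overline{\xi(1-\bar s)}$. Its zeros $\rho=\beta+i\gamma$ satisfy $0<\beta<1$, and
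\begin{equation}\label{eq:hadamard}
\Re\frac{\xi'}{\xi}(s)=\sum_\rho\Re\frac1{s-\rho}-e\,\Re\Big(\frac1s+\frac1{s-1}\Big).
\end{equation}
Moreover, $\log q\ll\calL$, and $L_\infty'/L_\infty(s)\ll\log(\calC+|s|)$ for $1\le\Re s\le2$.

For $0<\eta\le1$ put
\[
p(t):=\frac{\eta^2}{\eta^2+t^2},\qquad A(t):=\sum_\rho\Re\frac{\eta}{1+\eta+it-\rho}.
\]
All terms of $A(t)$ are positive, and \eqref{eq:hadamard} gives
\begin{equation}\label{eq:explicit}
-\eta\,\Re\frac{L'}{L}(1+\eta+it,\sigma\times\tilde\sigma')=e\,p(t)-A(t)+O\big(\eta\log(\calC+|t|)\big).
\end{equation}
For an isobaric sum $\Pi$ of unitary cuspidal representations we have $-L'/L(1+\eta,\Pi\times\tilde\Pi)\ge0$; see \cite[Lemma a]{HR}. Taking $\Pi=\sigma|\cdot|^{it}\boxplus\sigma'$ gives
\begin{equation}\label{eq:A}
A(t)\le2+O\big(\eta\log(\calC+|t|)\big).
\end{equation}
With $\eta=1$ this yields
\begin{equation}\label{eq:count}
\sum_\rho\frac1{1+(t-\gamma)^2}\ll\log(\calC+|t|).
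\end{equation}
The next lemma is the classical argument of Landau and Page; compare \cite{Tho}.

\begin{lemma}\label{lem:page}
If $c$ is sufficiently small, there is at most one exceptional zero. It is real if $\sigma\cong\sigma'$, or if $\sigma$ and $\sigma'$ are both self-dual.
\end{lemma}

\begin{proof}
Suppose that there are two, with ordinates $\gamma_1$ and $\gamma_2$. Take $\eta=\sqrt c/\calL$. Then
\[
A(t)\ge p(t-\gamma_1)+p(t-\gamma_2)-O(\sqrt c).
\]
Let $\Pi=\sigma|\cdot|^{i\gamma_1}\boxplus\sigma|\cdot|^{i\gamma_2}\boxplus\sigma'$, and apply \eqref{eq:explicit} to the nine factors of $L(s,\Pi\times\tilde\Pi)$. Put $x:=p(\gamma_1)+p(\gamma_2)$ and $y:=p(\gamma_1-\gamma_2)$. Up to $O(\sqrt c)$, the three diagonal factors contribute at most $3-3ex$. The two factors pairing the first two summands contribute at most $2y$. The other four contribute at most $2ex-4-4y$. The total is at most $-1+O(\sqrt c)$, which contradicts positivity.

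In the two cases of the last assertion, the set of zeros is stable under complex conjugation.
\end{proof}

\subsection{The normalizing factor}

We write $M_{Q'|Q}(s)=n_\alpha(s)R(s)$, where $R=\bigotimes_vR_v$ is the normalized operator. The normalizing factor is $L(s)/\big(\epsilon(s)L(s+1)\big)$, formed with the complete Rankin--Selberg $L$-function of the two Speh representations; see \cite{MS,FLM15}. This $L$-function is a product of shifts of the one for $\sigma\times\tilde\sigma'$, and the quotient telescopes to
\begin{equation}\label{eq:n}
n_\alpha(s)=\kappa\,q^{dd's}\prod_{l}\frac{\xi(s-l)}{\xi(s+1+l)}.
\end{equation}
Here $\kappa$ is a constant, and $l$ runs in integer steps from $|d-d'|/2$ to $(d+d')/2-1$.

\begin{lemma}\label{lem:n}
For $\lambda_\alpha=it$ with $|t|\le3\calC-1$ we have
\[
-\frac{n_\alpha'}{n_\alpha}(it)=2X_{ij}(\lambda)+O(\calL).
\]
\end{lemma}

\begin{proof}
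By the functional equation and \eqref{eq:hadamard},
\[
-\frac{n_\alpha'}{n_\alpha}(it)=2\sum_l\sum_\rho\Re\frac1{1+l+it-\rho}+O(\calL).
\]
Each $l\ge1/2$ contributes $O(\calL)$ by \eqref{eq:count}. The term $l=0$ occurs exactly when $d=d'$. If $\rho$ is not exceptional, then $|1+it-\rho|\gg1/\calL$. Hence, with $\eta=1/\calL$,
\[
\Re\frac1{1+it-\rho}\ll\Re\frac1{1+\eta+it-\rho}.
\]
By \eqref{eq:A}, these zeros contribute $O(\calL)$ in total.
\end{proof}

\subsection{The local operators}

We use three known properties of the operators $R_v$ on the $(\tau,K(\fq))$-vectors. They hold for all discrete data, including cuspidal data.
\begin{enumerate}
\item[(R1)] $R_v(s)$ is unitary on $i\R$ and holomorphic on $\Re s>-2/(n^2+1)$; see \cite[Proposition 4.2]{MS}.
\item[(R2)] For finite $v$, the matrix coefficients are rational functions of $q_v^{-s}$ of degree $O(1+v(\fq))$. They are constant if $v\nmid\fq$ and $v$ lies outside a fixed finite set. This is property (BD) for $\GL_n$; see \cite{FLM12,FLM15}.
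\item[(R3)] For infinite $v$, the operator $R_v(s)$ is rational in $s$. Its poles lie, with multiplicity, in $O(1)$ horizontal arithmetic progressions of fixed step and length $O(1+\|\tau\|)$; see \cite[Appendix]{MS} and \cite[pp.~620--621]{FLM15}.
\end{enumerate}

\begin{lemma}\label{lem:R}
We have $\|R'(it)\|\ll\calL$ for all real $t$. Also, $R$ has $O(\calL)$ poles in each box $|\Re s|\le2n$, $|\Im s-t|\le1$.
\end{lemma}

\begin{proof}
The second claim is immediate from (R2) and (R3). For the first, fix one of the half-planes $\pm\Re s>0$. By the maximum principle, $\|R_v(s)\|$ is bounded there by the inverse of the modulus of the Blaschke product formed with its poles. For finite $v$ we use the variable $q_v^{\mp s}$ in the unit disc.

Let $|\Re s|\le1/(n^2+1)$. By (R1), a pole $z$ at an infinite place contributes a factor $\exp O(|\Re s|/|\Re z|)$. A pole in the disc at a finite place contributes $\exp O(|\Re s|\log q_v)$. By (R1) and (R3), $\sum_z|\Re z|^{-1}\ll\log(2+\|\tau\|)$. Together with (R2), this gives $\|R(s)\|\le\exp O(\calL|\Re s|)$. Now apply Cauchy's estimate on a circle of radius $\asymp1/\calL$.
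\end{proof}

\subsection{Poles in the right half-plane}

Much more precise descriptions of these poles are available; see \cite{MW89,GS,Boi}. The following crude statement suffices and has a short proof.

\begin{lemma}\label{lem:Z}
Every $z\in Z_\alpha$ satisfies $1/(2n)\le\Re z\le n$. The number of $z\in Z_\alpha$ with $|\Im z-t|\le1$ is $O(\log(\calC+|t|))$.
\end{lemma}

\begin{proof}
For the poles of $M_{Q'|Q}$ this follows from \eqref{eq:n} and (R1). We consider the Eisenstein series, viewed on $\GL_{n_i+n_j}$. It converges for $\Re s>n/2$. We normalize $\lambda$ by $n_i\lambda_i+n_j\lambda_j=0$ and $\lambda_i-\lambda_j=s$.

The cuspidal constant term $\varphi_0$ of $\varphi$ has exponent
\[
\nu=\Big(\tfrac{1-d}2,\dots,\tfrac{d-1}2;\ \tfrac{1-d'}2,\dots,\tfrac{d'-1}2\Big).
\]
The cuspidal components of the Eisenstein series are sums of terms $M(w,\nu+\lambda)\varphi_0$ with exponent $w(\nu+\lambda)$; see \cite{BL}. Here $w$ runs over the shuffles of the two groups of blocks. A non-zero automorphic form has a non-zero cuspidal component, so the order of a pole is at most its largest order among these terms.

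Each $M(w,\nu+\lambda)$ is a product of at most $dd'$ rank-one operators for the pair $(\sigma,\sigma')$, evaluated at real shifts of $s$ of size at most $n$. The count now follows from \eqref{eq:count} and Lemma~\ref{lem:R}.

Suppose that $z$ is a pole with $0<\Re z<1/(2n)$, and let $\Phi$ be the leading Laurent coefficient. The term $w=1$ is entire, so the cuspidal exponents of $\Phi$ come from $w\ne1$. A proper initial segment of a shuffle consists of the first $x$ blocks of the first group and the first $y$ blocks of the second. The corresponding partial sum of the real part of the exponent is
\[
-\tfrac12mx(d-x)-\tfrac12m'y(d'-y)+mx\,\Re\lambda_i+m'y\,\Re\lambda_j.
\]
This is at most $-\frac12+n\Re z<0$, unless $(x,y)$ is $(d,0)$ or $(0,d')$. The first case forces $w=1$. In the second, the sum is $n_j\Re\lambda_j<0$.

By Langlands' criterion \cite[I.4.11]{MW95}, $\Phi$ is square-integrable. By \cite{MW89}, the coordinates of its cuspidal exponents differ by integers. This forces $z\in\frac12\Z$, a contradiction.
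\end{proof}

By Lemma~\ref{lem:Z}, the sum in \eqref{eq:W} is $O(\calL)$ for $|s|\le3\calC$. With Lemmas~\ref{lem:n} and \ref{lem:R}, we obtain
\begin{equation}\label{eq:Wbound}
W_\alpha(\lambda_\alpha)\ll\calL+X_{ij}(\lambda)\qquad\text{for }|\lambda_\alpha|\le3\calC-1.
\end{equation}

\section{The Pointwise Bound for \texorpdfstring{$\GL_n$}{GL(n)}}

\subsection{Proof of Theorem~\ref{thm:gln}}

A set of roots $\lambda_i-\lambda_j$ is a basis exactly when the pairs $\{i,j\}$ form a tree. Also $X_{ij}=X_{ji}$. So \eqref{eq:tree} follows from Theorem~\ref{thm:general} and \eqref{eq:Wbound}.

We turn to \eqref{eq:sharp}. Put $\ell:=\|T\|+\calL$ and $\eta:=1/\ell$. By assumption, $X_{ij}\ne0$ only if $\sigma_i\cong\sigma_j$ and $d_i=d_j$. The exceptional zero is then real, say $1-\delta_\alpha$. Let $\calE$ be the set of such roots $\alpha\in\Sigma_P$ with $\delta_\alpha<\eta$. For all other roots, $X_{ij}\le\ell$.

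The Eisenstein series induced from two copies of the same Speh representation vanishes at $s=0$. This is \cite[Proposition 6.3]{KS88} in the cuspidal case and is proved in \cite{GS} in general. By Lemma~\ref{lem:poles}, the function $u$ of Proposition~\ref{prop:member} vanishes on $\lambda_\alpha=0$ for each $\alpha\in\calE$. We will move the pole at $-\delta_\alpha$ to $-\eta$, and use this vanishing to pay for the move.

For $\alpha\in\calE$ and $Q\in\calP(M)$ put
\[
\chi_\alpha(s):=\frac{(s+\eta)(s-\delta_\alpha)}{(s-\eta)(s+\delta_\alpha)},\qquad\chi_Q(\lambda):=\prod_{\alpha\in\calE\setminus\Sigma_Q}\chi_\alpha(\lambda_\alpha).
\]
With $S$ as in \eqref{eq:S}, define
\[
\tilde S_{Q'|Q}:=\frac{\chi_Q}{\chi_{Q'}}S_{Q'|Q},\qquad\psi(\lambda):=\prod_{\alpha\in\calE}\frac{\lambda_\alpha+\delta_\alpha}{\lambda_\alpha+\eta},\qquad\tilde u:=\psi u.
\]
We have $|\chi_\alpha|=1$ on $i\R$ and $\chi_\alpha(-s)=\chi_\alpha(s)^{-1}$. So if $Q|^{\pm\alpha}Q'$ with $\alpha\in\calE$, then $\tilde S_{Q'|Q}(s)=S_{Q'|Q}(s)/\chi_\alpha(s)$. By \eqref{eq:n} and (R1), $S_{Q'|Q}(\delta_\alpha)=0$. Hence $\tilde S$ is again inner. Since
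\[
-\frac{\chi_\alpha'}{\chi_\alpha}(it)=\frac{2\delta_\alpha}{\delta_\alpha^2+t^2}+O(\ell),
\]
division by $\chi_\alpha$ cancels the main term in Lemma~\ref{lem:n}. Thus all rank-one derivatives of $\tilde S$ are $O(\ell)$ for $|t|\le3\calC-1$.

For each $Q$, the function $\psi\chi_Q$ is a product of factors $(\lambda_\beta+\delta_\alpha)/(\lambda_\beta+\eta)$ with $\beta=\pm\alpha\in\Sigma_Q$. Hence
\[
\tilde u\,\tilde S_{P|Q}=\psi\chi_Q\,uS_{P|Q}\in\calH_Q,
\]
and so $\tilde u\in\calK(\tilde S)$. Also $|\psi|\le1$ on $i\fa^*$, so $\|\tilde u\|_2\ll\|f\|_2$. Proposition~\ref{prop:kernel}(2) gives
\[
\|\nabla^j\tilde u\|\ll_j\ell^{r/2+j}\|f\|_2
\]
at all points within $O(\eta)$ of $\lambda$.

Let $\calE'$ be the set of $\alpha\in\calE$ with $|\lambda_\alpha|\le\eta$. The corresponding hyperplanes are distinct and pass within $O(\eta)$ of $\lambda$, and $\tilde u$ vanishes on each. Dividing by their equations one at a time with Taylor's formula, we get
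\[
\|\tilde u(\lambda)\|\ll\ell^{r/2}\|f\|_2\prod_{\alpha\in\calE'}\frac{|\lambda_\alpha|}{\eta}\ll\ell^{r/2}\|f\|_2\,|\psi(\lambda)|.
\]
Therefore $\|u(\lambda)\|\ll\ell^{r/2}\|f\|_2$. Taking the supremum over $f$ gives \eqref{eq:sharp}. \qed

\subsection{Proof of Theorem~\ref{thm:equiv}}

Assume (2). For $c$ small in terms of $c'$, non-isomorphic pairs have no exceptional zeros. So (1) follows from \eqref{eq:sharp}.

Now assume (1). Let $\beta+i\gamma$ be a non-trivial zero of $L(s,\sigma\times\tilde\sigma')$ with $\sigma\not\cong\sigma'$, and put $w:=(1-\beta)^{-1}$. We work on $G=\GL_{m+m'}$, with $\pi=\sigma\otimes\sigma'$ and $\lambda_1-\lambda_2=i\gamma$. Let $\fq$ be the product of the conductors, and let $\tau$ be a lowest $K_\infty$-type of the induced representation. Then a unit vector $\varphi$ of this level and type exists, and \eqref{eq:C} holds with
\[
\calL\ll\log\big(C(\sigma)C(\sigma')(3+|\gamma|)\big).
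\]
We must show that $w\ll\calL$, so we may assume that $w/\calL$ is large. Put $E:=\Eis(\varphi,\lambda)$.

Since $\sigma\not\cong\sigma'$, Langlands' inner product formula \cite[Proposition 15.3]{Art05} has no cross terms. Up to a fixed positive factor, it expresses $\|\Lambda^TE\|_2^2$ as an affine function of $T$ minus $\langle M_\alpha^{-1}M_\alpha'(i\gamma)\varphi,\varphi\rangle$. By Lemmas~\ref{lem:n} and \ref{lem:R},
\begin{equation}\label{eq:mass}
\|\Lambda^TE\|_2^2=c_2w+O(\|T\|+\calL),\qquad c_2>0.
\end{equation}

\emph{The mass lies at polynomial height.} Let $\|x\|$ be the least height of a representative of $x\in[G]$, and put $\Omega_Y:=\{\|x\|\le Y\}$ for $Y\ge2$. We have $\Lambda^TE=E$ on $\Omega_Y$ for some $T$ with $\|T\|\ll\log Y$. So \eqref{eq:mass} gives $\int_{\Omega_Y}|E|^2\ll w+\log Y$.

The function $E$ is $K(\fq)$-invariant. It is also an eigenfunction of the elliptic Laplacian of $G(F_\infty)$, with eigenvalue $\ll\calC^{O(1)}$. By elliptic regularity and the Sobolev inequality, there is a constant $N_0$ such that
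\[
|DE(x)|\ll_D\sqrt w\,\calC^{O_D(1)}\|x\|^{N_0}
\]
for every $D$ in the universal enveloping algebra.

Now fix $T$. By \cite[Lemma 1.4]{Art80},
\[
|\Lambda^TE(x)|\ll\sqrt w\,\calC^{O(1)}\|x\|^{-N_0-1}.
\]
The dependence on the level here is polynomial. Indeed, in the proof of that lemma the level enters only through Fourier expansions along abelian unipotent subquotients. Their frequencies lie in $(\Nm\fq)^{-1}$ times a fixed lattice, so each integration by parts costs $O(\Nm\fq)$.

By the Cauchy--Schwarz inequality on $\Omega_Y$,
\[
w\asymp\|\Lambda^TE\|_2^2=\langle E,\Lambda^TE\rangle\ll\sqrt w\,\Big(\int_{\Omega_Y}|E|^2\Big)^{1/2}+w\,\calC^{O(1)}Y^{-1}.
\]
Hence $\int_{\Omega_Y}|E|^2\gg w$ when $Y$ is a suitable fixed power of $\calC$.

\emph{Moving the mass to a fixed set.} Fix a right $K(1)$-invariant $f\in C_c^\infty([G])$ with $0\le f\le1$, whose average $f_0$ over the fibres of the determinant is everywhere positive. Let $\Omega$ be its support. Fix a finite place $\fp$ with uniformizer $p_0$. Let $\mu_j$ be the bi-$K_\fp$-invariant probability measure on $K_\fp\,\mathrm{diag}(p_0^j,1,\dots,1,p_0^{-j})\,K_\fp$.

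The group $\SL_{m+m'}(F_\fp)$ has a spectral gap on the orthogonal complement of the functions of the determinant; see \cite{COU}. Applying this to the archimedean derivatives of $f-f_0$ and using the Sobolev inequality, we get a constant $c_3>0$ with
\[
\int f(xg)\dd\mu_j(g)=f_0(x)+O\big(\|x\|^{O(1)}e^{-c_3j}\big).
\]
For some $j\ll\calL$, the left-hand side is therefore $\gg1$ on $\Omega_Y$. Thus
\[
w\ll\iint|E(x)|^2f(xg)\dd x\dd\mu_j(g)\le\sup_{g\in\mathrm{supp}\,\mu_j}\int_\Omega|E(xg^{-1})|^2\dd x.
\]
Each translate $E(\cdot\,g^{-1})$ equals $\Eis(\varphi_g,\lambda)$ for a unit vector $\varphi_g$ of type $\tau$ and level $\fq\fp^{2j}$. The logarithm of its complexity is $O(\calL)$. So (1) gives $w\ll\calL$, as required. \qed

\section{Proofs of the Applications}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
For (1), note that $X_{ij}(\lambda)\le|\lambda_i-\lambda_j-i\Im\rho_{ij}|^{-1}$ and apply \eqref{eq:tree}. Case (2) is contained in the second assertion of Theorem~\ref{thm:gln}. In case (3) the exceptional zeros are real by Lemma~\ref{lem:page}, so $X_{ij}\le(1-\rho_{ij})^{-1}\ll_\pi1$.
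\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:short}]
For each tree in \eqref{eq:tree}, use the differences $\lambda_i-\lambda_j$ along its edges as coordinates. Each ranges over an interval of length $O(h)$, and the integral of $X_{ij}$ over the whole line is at most $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eps}]
By \eqref{eq:tree} it suffices to show that $1-\Re\rho_{ij}\gg_\epsilon\calC^{-\epsilon}$. Thorner \cite[Theorems 1.1 and 1.2]{Tho} proves the following. For fixed cuspidal $\sigma'$ and every unitary cuspidal $\sigma$ on $\GL_m$, each zero $\beta+i\gamma$ of $L(s,\sigma\times\sigma')$ satisfies
\[
1-\beta\gg_{m,\sigma',\epsilon}\big(C(\sigma)(3+|\gamma|)\big)^{-\epsilon}.
\]
In case (1), one member of each pair is fixed or is a character. A character can be absorbed into the other member, so the estimate applies.

In case (2), the only further pairs are on $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$. By \cite{Ram,KS02}, their $L$-functions are products of standard $L$-functions of unitary cuspidal representations of degree at most $6$ and conductor $\calC^{O(1)}$. We apply the estimate with $\sigma'$ trivial.
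\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degenerate}]
By Theorem~\ref{thm:general} it suffices to show that $W_\alpha(it)\ll\log(3+|t|)$. Let $\xi_F$ be the completed Dedekind zeta function. The cuspidal exponent of $\varphi$ is $-\rho_M$, where $\rho_M$ is the half-sum of the positive roots of $M$.

Group the roots in the Gindikin--Karpelevich formula into strings for the principal $\mathfrak{sl}_2$ of the dual group of $M$, as in \cite{Heg}. Then $M_\alpha(s)$ is a product of factors $\xi_F(bs-l)/\xi_F(bs+1+l)$ with $b>0$ and $l\in\frac12\Z_{\ge0}$. The proof of Lemma~\ref{lem:n} and the classical zero-free region for $\zeta_F$ give $\|M_\alpha'(it)\|\ll\log(3+|t|)$.

For $Z_\alpha$ we follow Lemma~\ref{lem:Z}, working in the Levi subgroup of $Q_\alpha$. The constant term along the Borel subgroup is a sum over the Weyl elements $w$ which keep the positive roots of $M$ positive. Its coefficients are products of quotients of shifts of $\xi_F$. So $Z_\alpha$ lies in a vertical strip and has $O(\log(3+|t|))$ points with $|\Im z-t|\le1$.

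For each fundamental coweight $\varpi^\vee$ we have $\langle w\rho_M,\varpi^\vee\rangle\ge0$. Equality forces $wMw^{-1}$ to be the standard Levi subgroup attached to $\varpi^\vee$. If also $w\ne1$, then $\langle w\Re\lambda,\varpi^\vee\rangle<0$ for $\Re s>0$. Hence the leading coefficient at a pole $z$ with small positive real part is square-integrable. Its Casimir eigenvalue is then real, which forces $z$ to be real. There are only finitely many real poles, so $\Re z\gg1$ on $Z_\alpha$. The sum in \eqref{eq:W} is therefore $O(\log(3+|t|))$.
\end{proof}

\end{document}
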